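\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\dl}{d\log}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\reg}{\operatorname{reg}}

\begin{document}

\title{Regulators as Mahler measures via twisted determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

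\begin{abstract}
Deninger showed how to read a Mahler measure as a regulator. We prove a converse, valid in every dimension. Up to rational factors, the Mahler measures of rational functions over $\Q$ are exactly the real parts of suitably normalized integrals of logarithmic forms over semi-algebraic sets. They include all the Beilinson regulator periods attached to a smooth projective variety at a non-positive integer. In particular, for every newform $f$ of weight at least two with rational coefficients and every $j\ge 0$, the number $L'(f,-j)$ is a rational multiple of such a Mahler measure. All these numbers are also rational combinations of spanning tree entropies of periodic graphs.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The {\em Mahler measure\/} $m(R)$ of a non-zero rational function $R(z_1,\dots,z_d)$ is the average of $\log|R|$ over the unit torus $\T^d$. Its relation to $L$-functions goes back to Smyth's formula $m(1+z_1+z_2)=L'(\chi_{-3},-1)$~\cite{Smy}. Deninger~\cite{Den} accounted for identities of this kind by interpreting Mahler measures as regulators, which the conjectures of Beilinson~\cite{Bei1} tie to $L$-values, and Boyd~\cite{Boy} found hundreds of further examples numerically. In all this work the polynomial comes first, and one looks for the $L$-function afterwards.

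Much less is known about the {\em inverse problem\/}: is a given regulator, or a given $L$-value, a rational multiple of a Mahler measure? For odd quadratic Dirichlet characters, Chinburg~\cite{Chi} conjectured in 1984 that the answer is positive if rational functions over $\Q$ are allowed. Hokken, Mehrabdollahei and Ringeling~\cite{HMR} obtained $L'(\chi,-1)$ with cyclotomic coefficients, and Guo and Tao~\cite{GT} recently proved the conjecture, realizing $L'(\chi,1-2k)$ in $2k$ variables. For elliptic curves the inverse problem was taken up by Pengo~\cite{Pen}, who realized $L'(E,0)$ up to the logarithm of an algebraic number when $E$ has complex multiplication by a maximal order. The other results known to us concern particular curves and modular forms of small weight~\cite{RZ,Sam,PRS,Bru}, or assume Beilinson's conjectures~\cite{Tri}.

In this article we solve the inverse problem, with rational functions as in Chinburg's conjecture, for varieties of {\em any\/} dimension.

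Our approach has a point in common with Cimasoni's treatment of the critical Ising model~\cite{Cim}. He twists the Kac-Ward determinant of an isoradial graph by a unitary character, studies the result as a function of the character, and shows that in genus one it is proportional to the determinant of a twisted Laplacian. The average of its logarithm is a Mahler measure. By the formulas of Baxter~\cite{Bax} and Kenyon~\cite{Ken}, it is also a sum of logarithms and dilogarithms, with one term for each rhombus. We go in the opposite direction: starting from a logarithmic integral, we build determinants on a torus of characters whose averages reproduce it. The Kac-Ward matrices themselves will not be needed. The common point is the operation of twisting, applied here in turn to an algebraic character, to a slowly varying character, and to a character of order two.

The integrals in question are easily described. Call $\ell$ a {\em logarithm\/} if $e^\ell$ is a complex-valued semi-algebraic function defined over the algebraic numbers. Take a polynomial with rational coefficients in expressions $\ell/2\pi i$ and $d\ell/2\pi i$, and integrate it over a semi-algebraic set. If the integral converges absolutely, we call it a {\em logarithmic period\/} (Definition~\ref{def:period}). Let $\Lambda$ be the $\Q$-vector space spanned by these numbers.

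\begin{thmintro}
A real number is a rational multiple of the Mahler measure of a rational function over $\Q$ if and only if it equals $\re(2\pi i\,I)$ for some $I\in\Lambda$. The numerator and the denominator of the rational function can be chosen without zeros on the torus.
\end{thmintro}

Theorem~\ref{thm:main} also bounds the number of variables. Our main application is the following converse to Deninger's result (Theorem~\ref{thm:reg}). The range $q\ge p$ is the one attached to the $L$-function of $H^{p-1}(X)$ at the integers $p-q\le 0$.

\begin{thmintro}
Let $X$ be a smooth projective variety over $\Qb$ and let $q\ge p\ge 1$. For every motivic cohomology class $\xi\in H^p_{\mathrm{mot}}(X,\Q(q))$ and every $\gamma\in H_{p-1}(X(\C);\Q)$, the regulator period $(2\pi i)^{1-q}\langle\reg\xi,\gamma\rangle$ is a rational multiple of the Mahler measure of a rational function over $\Q$.
\end{thmintro}

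Combined with the proven cases of Beilinson's conjectures, this gives the analogue of Chinburg's conjecture for modular forms (Theorem~\ref{thm:modular}).

\begin{thmintro}
Let $f$ be a newform of weight $k\ge 2$ with rational Fourier coefficients. For every integer $j\ge 0$ there exist $r\in\Q$ and polynomials $P,Q$ with integer coefficients such that
\[
L'(f,-j)=r\,m(P/Q).
\]
\end{thmintro}

This covers $L'(E,-j)$ for every elliptic curve $E$ over $\Q$, and $L'(\Delta,-j)$ for Ramanujan's form of weight twelve. We obtain similar results for Dedekind zeta functions and multiple zeta values. We also show that $m(P)m(Q)m(R)/\pi^2$ is always a rational multiple of a Mahler measure, and that all these numbers can be expressed through twisted Laplacians of graphs.

Two limitations should be stated. We obtain quotients of integer polynomials rather than single integer polynomials, and we use more variables than one expects to be necessary. In the special case of odd quadratic characters, the result of~\cite{GT} is therefore sharper than ours.

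\medskip

Here is the plan of the article. Section~\ref{sec:periods} introduces logarithmic periods and reduces them first to integrals over cubes (Proposition~\ref{prop:cube}), then to integrals over tori (Proposition~\ref{prop:torus}). Section~\ref{sec:twist} turns the latter into Mahler measures by twisting (Proposition~\ref{prop:twist}). Section~\ref{sec:main} contains the three theorems above, and ends with the comparison with discrete Laplacians (Theorem~\ref{thm:Delta}).

\section{Logarithmic periods}
\label{sec:periods}

The purpose of this section is to bring an arbitrary logarithmic period into a standard form. After the definitions (Subsection~\ref{sub:def}), we cut the domain into cubes (Subsection~\ref{sub:cubes}), remove the singularities of the integrand (Subsection~\ref{sub:sing}), and finally remove the corners of the cubes (Subsection~\ref{sub:tori}).

\subsection{Logarithmic forms}
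\label{sub:def}

We regard $\Qb$ as a subfield of $\C=\R^2$. {\em All semi-algebraic sets and functions are defined over $\Qb\cap\R$.} A complex-valued function is {\em Nash\/} if it is real analytic and semi-algebraic or, equivalently, real analytic and algebraic over the field generated by $\Qb$ and the coordinates. A Nash function on a closed cube is understood to be Nash on a neighborhood of it. We refer to~\cite{BCR} for these notions, and write $\Log$ for the principal logarithm.

\begin{definition}
\label{def:period}
Let $D\subset\R^n$ be an open semi-algebraic set. A {\em logarithm\/} on $D$ is a $C^1$ function $\ell\colon D\to\C$ such that $e^\ell$ is semi-algebraic. A {\em logarithmic form of length at most $N$\/} is a $\Q$-linear combination $\Omega$ of products
\begin{equation}
\label{equ:product}
(2\pi i)^{-r-n}\,\ell_1\cdots\ell_r\;d\ell_{r+1}\wedge\dots\wedge d\ell_{r+n},\qquad r+n\le N,
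\end{equation}
whose {\em entries\/} $\ell_j$ are logarithms. It is {\em pure\/} if $r=0$ in each product. If $\Omega$ is absolutely integrable, then $\int_D\Omega$ is a {\em logarithmic period\/} of length at most $N$. The $\Q$-vector space spanned by all logarithmic periods is denoted by $\Lambda$.
\end{definition}

The individual products are not required to be integrable. By cell decomposition, integrals of such forms over oriented semi-algebraic manifolds also lie in $\Lambda$. By Fubini's theorem, $\Lambda$ is a ring. The basic example is
\begin{equation}
\label{equ:easy}
\frac{m(R)}{2\pi i}=\frac{1}{(2\pi i)^{d+1}}\int_{\T^d}\log|R|\;\dl z_1\wedge\dots\wedge\dl z_d\in\Lambda
\end{equation}
for any non-zero $R\in\Qb(z_1,\dots,z_d)$.

Let $B$ be a product of circles, spheres and copies of $[0,1]$, of total dimension $N$. We write $\LL(B)$ for the set of continuous functions $g\colon B\to\C$ such that $e^g$ is Nash. This is a $\Q$-vector space, so its elements can be made uniformly small by dividing them by an integer. We write $\Lambda(B)$ for the $\Q$-span of the numbers
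\[
(2\pi i)^{-N}\int_B dg_1\wedge\dots\wedge dg_N,\qquad g_1,\dots,g_N\in\LL(B).
\]

\subsection{Cubical decompositions}
\label{sub:cubes}

A {\em cubical decomposition\/} is a finite family of Nash maps $\phi\colon[0,1]^n\to[0,1]^n$ which restrict to diffeomorphisms from $(0,1)^n$ onto disjoint open sets, whose union has full measure. Such decompositions can be composed. A function on $(0,1)^n$ is {\em normal\/} if it equals $t^\alpha u(t)$, where $\alpha\in\Z^n$ and $u$ is Nash and without zeros on $[0,1]^n$.

The next lemma is a form of rectilinearization. The argument is the classical one based on Jung's method (compare~\cite{Par}). We include it because we need disjoint cubes and control of the field of definition.

\begin{lemma}
\label{lemma:rect}
Given finitely many semi-algebraic functions $f\colon(0,1)^n\to\C$, there is a cubical decomposition such that each $f\circ\phi$ is normal or identically zero.
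\end{lemma}

\begin{proof}
We begin with two observations.

(a) Finitely many Laurent monomials $t^\alpha$ can be totally ordered by divisibility, by means of a cubical decomposition into monomial maps. Indeed, in the coordinates $s_j=-\log t_j$ the cube is an orthant. Cut it along the hyperplanes $\langle\alpha-\beta,s\rangle=0$ and subdivide the pieces into rational simplicial cones. Integral generators of each cone give the required map. Such maps preserve normality. Hence a non-empty sum of positive normal functions can be made normal, and so can $f_1+if_2$ if $f_1,f_2$ are real and normal. In particular we may assume that the given functions are real.

(b) Let $U\subset\C$ be a convex open neighborhood of $[0,1]$. A holomorphic function on $U^n$ without zeros off the coordinate hyperplanes is a monomial times a function without zeros. Thus if a product of Nash functions on $[0,1]^n$ is normal, then so is each factor.

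We argue by induction on $n$, the case $n=0$ being trivial. Consider first a non-zero real polynomial $P(y',y)$, with $y'\in\R^{n-1}$. Where its leading coefficient $c(y')$ does not vanish, we have
\[
P^2=c^2\prod_{j=1}^d\big((y-a_j)^2+b_j^2\big)
\]
with real semi-algebraic functions $a_j,b_j$ of $y'$. Put $a_0=0$ and $a_{d+1}=1$, and apply the induction hypothesis to $c$, to the $b_j$ and to all the differences $a_j-a_k$. On each resulting cube the order of the $a_j$ is constant. Those with values in $[0,1]$ are zero or bounded normal functions, so they are Nash on the closed cube. Their graphs cut the range $0<y<1$ into bands $a<y<a'$.

Parametrize the lower half of such a band by $y=a+s(a'-a)/2$ with $s\in(0,1)$; the upper half is treated symmetrically. Then
\[
|y-a_j|=
\begin{cases}
(a-a_j)+s(a'-a)/2&\text{if $a_j\le a$;}\\
(a_j-a')+(1-s/2)(a'-a)&\text{if $a_j\ge a'$.}
\end{cases}
\]
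So $P^2$ is a sum of positive normal functions. By (a) it can be made normal, and then $P$ is normal by (b). Taking a product, we can treat finitely many polynomials at once.

Now let $f$ be a real semi-algebraic function. There are non-zero polynomials $c,G$ on $\R^n$ and a monic polynomial $A(T)$ with the following properties. The coefficients of $A$ are polynomials on $\R^n$, its discriminant and constant term are non-zero, and on $\{G\neq 0\}$ the function $f$ is continuous and $cf$ is a root of $TA(T)$. Make $c$, $G$, the discriminant and the constant term normal, for all the given functions simultaneously.

For $U$ small enough, the roots of $A$ now form a covering of $(U\setminus\{0\})^n$ of degree $d=\deg A$. The substitution $t_j\mapsto t_j^e$, with $e$ a multiple of $d!$, kills its monodromy. The roots become single-valued and are locally bounded, so they extend holomorphically across the coordinate hyperplanes. They are normal by (b). On the open cube the roots of $TA(T)$ are distinct, so the continuous function $cf$ coincides with one of them throughout. Hence $f$ is zero or normal.
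\end{proof}

\subsection{Removing the singularities}
\label{sub:sing}

Our first reduction is the following.

\begin{proposition}
\label{prop:cube}
Every logarithmic period of length at most $N$ belongs to $\sum_{k=0}^N\Lambda([0,1]^k)$.
\end{proposition}

The proof uses two lemmas. The first one is the differential form of the classical expression of a Dennis-Stein symbol as a Steinberg symbol~\cite{DSt}. It will be used again in the next subsection.

\begin{lemma}
\label{lemma:DS}
Let $t\in[0,1]$ be a coordinate on $B$, and let $g\in\LL(B)$ vanish on $\{t=0\}$. For a large integer $K$, the function $\kappa=(1-e^{g/K})/t$ is Nash on $B$, and $|\kappa|<1/2$. Suppose that $t=ww'$, where $w,w'$ are smooth functions of modulus at most one on $B$ or on a manifold mapping to $B$. Set $a=2\kappa w'$, $b=w/2$ and
\[
u=\Log(1-a)-\Log(1-ab),\qquad v=\Log(1-b)-\Log(1-ab).
\]
Then $\dl w\wedge dg=K\,du\wedge dv$ wherever $w\neq0$, and $u$ vanishes wherever $\kappa$ does.
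\end{lemma}

\begin{proof}
The claims on $\kappa$ hold because $g/t$ is analytic and $B$ is compact. Since $|a|,|b|<1$, the functions $u,v$ are well defined, and $u=0$ where $a=0$. We have
\[
du=\frac{1}{1-ab}\Big(-\frac{1-b}{1-a}\,da+a\,db\Big),\qquad
dv=\frac{1}{1-ab}\Big(b\,da-\frac{1-a}{1-b}\,db\Big).
\]
Therefore
\[
du\wedge dv=\frac{da\wedge db}{1-ab}=\dl b\wedge\dl(1-ab).
\]
It remains to note that $1-ab=e^{g/K}$.
\end{proof}

Consider a product~(\ref{equ:product}) on $(0,1)^n$ in which each entry is either one of the functions $\log t_j$ or an element of $\LL([0,1]^n)$. We call it {\em balanced\/} if, whenever the factor $\dl t_j$ occurs, some entry in $\LL([0,1]^n)$ vanishes on $\{t_j=0\}$.

\begin{lemma}
\label{lemma:balanced}
Balanced products are absolutely integrable. Every logarithmic period $\int_D\Omega$ of length at most $N$ is a $\Q$-linear combination of integrals of balanced products of length at most $N$, which are pure if $\Omega$ is pure.
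\end{lemma}

\begin{proof}
Let $J$ be the set of indices $j$ such that $\dl t_j$ occurs in a given product. In its other differentials, only the derivatives in the directions outside $J$ contribute. If an entry vanishes on $\{t_j=0\}$ for all $j$ in some subset $I\subset J$, then this entry and its derivatives in those directions are divisible by $\prod_{j\in I}t_j$. For a balanced product these sets $I$ cover $J$. Its coefficient is therefore bounded by a polynomial in the $|\log t_j|$, which proves the first claim.

For the second, we may assume that $D\subset(0,1)^n$. Apply Lemma~\ref{lemma:rect} to the indicator function of $D$ and to all the functions $e^\ell$, extended by zero. Each open cube is mapped either into $D$ or into its complement, and we consider a cube of the first kind. On it, each entry has the form $\sum_j\alpha_j\log t_j+g$ with $\alpha_j\in\Z$ and $g\in\LL([0,1]^n)$. For $j=1,\dots,n$ in turn, write
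\[
g=g|_{t_j=0}+(g-g|_{t_j=0}).
\]
Expanding, we obtain a combination of products in which, for every $j$, each entry $g$ is either independent of $t_j$ or zero on $\{t_j=0\}$.

Call such a product {\em bad at $j$\/} if it contains $\dl t_j$ and all its entries $g$ are independent of $t_j$. It then depends on $t_j$ only through a factor $t_j^{-1}(\log t_j)^k$. By the argument of the first paragraph, a product which is not bad at $j$ is integrable in $t_j$ for fixed values of the other variables. By Fubini's theorem, the sum of the terms that are bad at $1$ is thus integrable in $t_1$ for almost all values of the other variables. As this sum is $t_1^{-1}$ times a polynomial in $\log t_1$, it vanishes. Delete these terms, and repeat the argument for $j=2,\dots,n$. The remaining products are balanced.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cube}]
By Lemma~\ref{lemma:balanced}, it is enough to treat a balanced product $(2\pi i)^{-r-n}\ell_1\cdots\ell_r\,\omega$, where $\omega$ is the wedge product of the $n$ differentials. We may assume that those $\ell_j$ which lie in $\LL([0,1]^n)$ are uniformly small. With new variables $s_1,\dots,s_r\in(0,1)$, put
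\[
L_j=\Log\big(1+s_j(e^{\ell_j}-1)\big).
\]
For both kinds of entries we have $\int_0^1\partial_{s_j}L_j\,ds_j=\ell_j$ and $\int_0^1|\partial_{s_j}L_j|\,ds_j\le 2|\ell_j|$. Hence the pure form $(2\pi i)^{-r-n}dL_1\wedge\dots\wedge dL_r\wedge\omega$ is absolutely integrable on $(0,1)^{r+n}$, and has the same integral.

Applying Lemma~\ref{lemma:balanced} once more, we are reduced to a pure balanced product on a cube of dimension $k\le N$. Suppose that it contains $\dl t_j$, and let $g$ be an entry vanishing on $\{t_j=0\}$. Lemma~\ref{lemma:DS} with $w=t_j$ and $w'=1$ replaces $\dl t_j\wedge dg$ by $K\,du\wedge dv$, with $u,v\in\LL([0,1]^k)$. If $g$ vanishes on another face $\{t_i=0\}$, then so do $\kappa$ and $u$. The new product is therefore still balanced, and it has one singular factor fewer. After at most $k$ steps, all entries lie in $\LL([0,1]^k)$.
\end{proof}

\subsection{From cubes to tori}
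\label{sub:tori}

We now show that an interval can be traded for three circles, as long as another interval remains.

\begin{proposition}
\label{prop:torus}
For $a\ge0$ and $k\ge 2$, we have
\[
\Lambda(\T^a\times[0,1]^k)\subset\Lambda(\T^{a+3}\times[0,1]^{k-1}).
\]
Consequently $\Lambda([0,1]^k)\subset\Lambda(\T^{3k-3}\times[0,1])$ for all $k\ge 1$.
\end{proposition}

Write $B=\T^a\times[0,1]^k$ and $N=a+k$. We say that a product $dg_1\wedge\dots\wedge dg_N$ with entries in $\LL(B)$ is {\em pinched\/} if, for some interval coordinate $t$, one entry vanishes on $\{t=0\}$ and another one vanishes on $\{t=1\}$. The proposition follows at once from the next two lemmas.

\begin{lemma}
\label{lemma:pinch}
If $k\ge2$, every product $dg_1\wedge\dots\wedge dg_N$ with entries in $\LL(B)$ is a $\Q$-linear combination of pinched products.
\end{lemma}

\begin{proof}
Let $s,t$ be two interval coordinates. Write each entry as $g|_{t=0}+(g-g|_{t=0})$ and expand. The term in which all entries are independent of $t$ is zero. In every other term, keep one entry vanishing on $\{t=0\}$, write each of the remaining entries as $g|_{t=1}+(g-g|_{t=1})$, and expand again. Each resulting product is pinched, or has at most one entry depending on $t$.

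Apply the same procedure in the variable $s$ to the products of the latter kind. This creates no new dependence on $t$. We are left with products in which at most one entry depends on $t$ and at most one on $s$. Such a product is zero unless it has the form $\pm df\wedge dg\wedge\omega$, where $f$ is independent of $s$, $g$ is independent of $t$, and the $N-2$ entries of $\omega$ are independent of both.

Set $f_0=f|_{t=0}$ and $f_1=f|_{t=1}$. These functions and the entries of $\omega$ depend on only $N-2$ variables, so $df_0\wedge\omega=df_1\wedge\omega=0$. We may assume that $g$ is uniformly small. The function
\[
h=\Log\big(1+(1-t)(e^g-1)\big)\in\LL(B)
\]
equals $g$ on $\{t=0\}$ and vanishes on $\{t=1\}$. Now
\[
df\wedge dg\wedge\omega=d(f-f_0)\wedge dh\wedge\omega+d(f-f_1)\wedge d(g-h)\wedge\omega,
\]
and both products on the right are pinched.
\end{proof}

\begin{lemma}
\label{lemma:sphere}
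If $\Omega=dg_1\wedge\dots\wedge dg_N$ is pinched, then $(2\pi i)^{-N}\int_B\Omega$ belongs to $\Lambda(\T^{a+3}\times[0,1]^{k-1})$.
\end{lemma}

\begin{proof}
Write $B=B'\times[0,1]$, where $g_1$ vanishes on $\{t=0\}$ and $g_2$ on $\{t=1\}$. Map the sphere $S^3=\{|w_1|^2+|w_2|^2=1\}\subset\C^2$ onto $[0,1]$ by $t=|w_1|^2$. On $B'\times S^3$, consider
\[
\widetilde\Omega=\dl w_1\wedge\dl w_2\wedge\Omega.
\]
Since $\Omega$ has top degree on $B$, only the arguments of $w_1$ and $w_2$ contribute. Integrating over them gives
\[
(2\pi i)^{-N-2}\int_{B'\times S^3}\widetilde\Omega=\pm(2\pi i)^{-N}\int_B\Omega.
\]
Apply Lemma~\ref{lemma:DS} to $g_1$ with $t=w_1\overline{w}_1$, and to $g_2$ with $1-t=w_2\overline{w}_2$. Off the null set $\{w_1w_2=0\}$, we find that $\widetilde\Omega$ is an integer multiple of
\[
du_1\wedge dv_1\wedge du_2\wedge dv_2\wedge dg_3\wedge\dots\wedge dg_N.
\]
All the entries of this product lie in $\LL(B'\times S^3)$.

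Finally, there is a Nash map $F\colon\T^3\to S^3$ of degree one. To construct it, take a continuous map of degree one, approximate it uniformly by an $\R^4$-valued trigonometric polynomial with rational coefficients, and divide by the norm. Pulling back by $\mathrm{id}\times F$ preserves the integral, and sends $\LL(B'\times S^3)$ into $\LL(B'\times\T^3)$.
\end{proof}

\section{Mahler measures and twisting}
\label{sec:twist}

We view $\T^d$ as the group of unitary characters of $\Z^d$. For $\varphi\in(\C^*)^d$, the {\em twist\/} of a Laurent polynomial $P$ by $\varphi$ is
\[
P^\varphi(z)=P(\varphi_1z_1,\dots,\varphi_dz_d).
\]
Let $\M_d$ be the $\Q$-vector space spanned by the numbers $m(P)$, where $P\in\Q[z_1^{\pm1},\dots,z_d^{\pm1}]$ has no zero on $\T^d$. Then $\M_d\subset\M_{d+1}$. Since $m(PQ)=m(P)+m(Q)$, each element of $\M_d$ can be written $r\,m(P/Q)$, with $r\in\Q$ and with integer polynomials $P,Q$ having no zero on $\T^d$. This section shows in three steps that the integrals obtained above lead to elements of these spaces.

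\subsection{Twisting by an algebraic character}

A unitary twist does not change the Mahler measure, while a twist far from unitary makes it elementary. An algebraic character can do both, in different embeddings.

\begin{proposition}
\label{prop:Galois}
Let $d\ge 1$. If $P\in\Qb[z_1^{\pm1},\dots,z_d^{\pm1}]$ has no zero on $\T^d$, then $m(P)\in\M_d$.
\end{proposition}

\begin{proof}
We first check that $\log\lambda\in\M_1$ for every algebraic number $\lambda>0$. The field $F=\Q(\lambda)\subset\R$ is dense in $F\otimes\R$. So there is $\beta\in F$ such that $\beta$ and $\lambda\beta$ are greater than one, while their images under all the other embeddings of $F$ have modulus less than one. The characteristic polynomials of $\beta$ and $\lambda\beta$ over $\Q$ have no zero on $\T$. By Jensen's formula, their Mahler measures are $\log\beta$ and $\log\lambda+\log\beta$.

Now choose a number field $F\subset\R$ such that $F(i)$ contains the coefficients of $P$. Choose $a\in\Z^d$ such that $\langle a,\alpha\rangle$ takes distinct values on the exponents $\alpha$ of $P$, and put $\varphi(u)=(u^{a_1},\dots,u^{a_d})$. There is $\rho>1$ with the following property. For every embedding $\sigma\colon F(i)\to\C$ and every $u$ with $\max(|u|,|u|^{-1})>\rho$, the coefficient of $(\sigma P)^{\varphi(u)}$ with the largest or the smallest value of $\langle a,\alpha\rangle$ has modulus greater than the sum of the moduli of the others.

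In this situation $(\sigma P)^{\varphi(u)}=cz^\alpha(1+S)$, where $|S|<1$ on $\T^d$ and the exponents of $S$ lie in an open half-space bounded by $a^\perp$. So this polynomial has no zero on $\T^d$. As no positive power of $S$ has a constant term, its Mahler measure is $\log|c|$.

Pick $w\in F$ with $|w|<2$ and with $|\sigma w|>\rho+1$ for all the other embeddings of $F$, and let $u$ satisfy $u+u^{-1}=w$. The product
\[
Q=\prod_{\sigma\colon F(i,u)\to\C}(\sigma P)^{\varphi(\sigma u)}
\]
has rational coefficients. If $\sigma$ is the identity on $F$, then $|\sigma u|=1$, and $\sigma P$ is either $P$ or its complex conjugate. The corresponding factor has no zero on $\T^d$ and has Mahler measure $m(P)$. For every other $\sigma$, the previous paragraph applies. Hence $Q$ has no zero on $\T^d$, and $m(Q)=e\,m(P)+\log\lambda$ for an integer $e\ge1$ and an algebraic number $\lambda>0$.
\end{proof}

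\begin{remark}
The first paragraph of this proof is the usual construction of Pisot numbers, and $u$ is modelled on a Salem number. The passage from algebraic to rational coefficients is what separates the result of~\cite{HMR} from that of~\cite{GT}, and we make no claim of priority for this step.
\end{remark}

\subsection{Nash functions and determinants}

For a Nash function $x$ without zeros on $\T^n$, we again write $m(x)$ for the average of $\log|x|$. To separate $x$ from its other branches, we use the description of Nash functions by normalization due to Artin and Mazur~\cite{AM}.

\begin{proposition}
\label{prop:Nash}
If $x$ is a Nash function without zeros on $\T^n$, then $m(x)\in\M_{n+1}$.
\end{proposition}

\begin{proof}
The function $x$ extends holomorphically to a connected neighborhood $U$ of $\T^n$ in $(\C^*)^n$, and is algebraic over $\OO=\Qb[z_1^{\pm1},\dots,z_n^{\pm1}]$. Let $E$ be the field of meromorphic functions on $U$ generated by $\OO$ and $x$, and let $A$ be the integral closure of $\OO$ in $E$. The elements of $A$ are holomorphic on $U$. The complex points of $\operatorname{Spec}A$ form a normal variety $Y$ with a finite map $\pi\colon Y\to(\C^*)^n$, and evaluation defines a holomorphic section $s\colon U\to Y$.

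By Zariski's theorem, a normal variety is locally irreducible as an analytic space. The set $s(U)$ is a closed analytic subset of $\pi^{-1}(U)$ of pure dimension $n$, so it is also open. It follows that $\pi^{-1}(\T^n)$ is the disjoint union of $Z=s(\T^n)$ and of a compact set $Z'$.

We may assume that $x\in A$. Indeed, $x$ is a rational function on the normal variety $Y$ which is holomorphic near $Z$, so it is regular at each point of $Z$. The generators $b_j$ of the ideal $\{b\in A\mid bx\in A\}$ thus have no common zero on $Z$. Approximate the continuous functions $\overline{b}_j/\sum_k|b_k|^2$ on $\T^n$ by elements $c_j\in\OO$. Then $b=\sum_j c_jb_j$ and $bx$ are elements of $A$ without zeros on $Z$, and $m(x)=m(bx)-m(b)$.

Next, for each $\varepsilon>0$ there is $h_0\in A$ with $|h_0-1|<\varepsilon$ on $Z$ and $|h_0|<\varepsilon$ on $Z'$. To see this, fix $z\in\T^n$ and choose a regular function on $Y$ equal to $1$ at $s(z)$ and to $0$ on the rest of the finite fiber $\pi^{-1}(z)$. As $Z$ and $Z'$ are compact, it satisfies the required inequalities over a neighborhood of $z$. Combine finitely many such functions by a partition of unity on $\T^n$. Then approximate the partition of unity by Laurent polynomials, and all coefficients by algebraic numbers.

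Take a large integer $C$, then $\varepsilon$ small, and set $h=Ch_0$. Both $h$ and $hx$ have modulus greater than one on $Z$ and less than one on $Z'$. Consider the determinant
\[
P_h(z,y)=\det(y-h)\in\OO[y],
\]
where $h$ acts by multiplication on the vector space $E$ over $\Qb(z_1,\dots,z_n)$. For $z$ outside a proper algebraic subset, its roots in $y$ are the values of $h$ at the points of $\pi^{-1}(z)$, each point being counted once. Such $z$ form a dense subset of $\T^n$ of full measure. Since $|h|$ stays away from one on $Z\cup Z'$, the polynomial $P_h$ has no zero on $\T^{n+1}$. Jensen's formula in the variable $y$ gives $m(P_h)=m(h\circ s)$. The same holds for $hx$, and therefore
\[
m(x)=m(P_{hx})-m(P_h).
\]
We conclude by Proposition~\ref{prop:Galois}.
\end{proof}

\subsection{Twisting by a variable character}

We now let the twist depend on the point of the torus. The resulting change of variables is the one behind the Lagrange-Good inversion formula~\cite{Goo}.

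\begin{proposition}
\label{prop:twist}
If $I\in\Lambda(\T^n\times[0,1])$, then $\re(2\pi i\,I)\in\M_{n+1}$.
\end{proposition}

\begin{proof}
By Stokes' theorem, it suffices to show that
\begin{equation}
\label{equ:goal}
\re\Big((2\pi i)^{-n}\int_{\T^n}g_0\,dg_1\wedge\dots\wedge dg_n\Big)\in\M_{n+1}
\end{equation}
for all $g_0,\dots,g_n\in\LL(\T^n)$. For some $\delta>0$, these functions extend holomorphically to a neighborhood of the closure of
\[
U_\delta=\{z\in\C^n\mid e^{-\delta}<|z_j|<e^\delta\text{ for all }j\}.
\]
For small $\varepsilon\in\Q^n$, set
\[
\Phi(z)=\big(z_1e^{\varepsilon_1g_1(z)},\dots,z_ne^{\varepsilon_ng_n(z)}\big).
\]
For $w\in U_{\delta/2}$, the contraction principle gives a unique small solution $\zeta(w)\in\C^n$ of the equations $\zeta_j=-\varepsilon_jg_j(w_1e^{\zeta_1},\dots,w_ne^{\zeta_n})$, and it depends holomorphically on $w$. The map $\Psi(w)=(w_je^{\zeta_j(w)})_j$ from $U_{\delta/2}$ to $U_\delta$ is homotopic to the inclusion and satisfies $\Phi\circ\Psi=\mathrm{id}$.

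Since $\varepsilon$ is rational, the components of $\Phi$ are algebraic over $\Qb(z_1,\dots,z_n)$. They are algebraically independent, as $\Phi$ is a local biholomorphism. Comparing transcendence degrees, we see that the components of $\Psi$ and the function $x=e^{g_0}\circ\Psi$ are algebraic over $\Qb(w_1,\dots,w_n)$. So $x$ is a Nash function without zeros on $\T^n$.

The holomorphic $n$-form
\[
\Theta_\varepsilon=g_0\,(\dl z_1+\varepsilon_1dg_1)\wedge\dots\wedge(\dl z_n+\varepsilon_ndg_n)
\]
is closed, and $\Psi^*\Theta_\varepsilon=(g_0\circ\Psi)\,\dl w_1\wedge\dots\wedge\dl w_n$. Hence, by Proposition~\ref{prop:Nash},
\[
\re\Big((2\pi i)^{-n}\int_{\T^n}\Theta_\varepsilon\Big)=\re\Big((2\pi i)^{-n}\int_{\T^n}\Psi^*\Theta_\varepsilon\Big)=m(x)\in\M_{n+1}.
\]
The left-hand side is a polynomial in $\varepsilon$, of degree at most one in each variable. Its coefficients are rational combinations of its values at small rational points, so they lie in $\M_{n+1}$. The coefficient of $\varepsilon_1\cdots\varepsilon_n$ is the number in~(\ref{equ:goal}).
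\end{proof}

\section{Regulators as Mahler measures}
\label{sec:main}

Putting the last two sections together gives our description of Mahler measures (Theorem~\ref{thm:main}). We apply it to Beilinson's regulator (Theorem~\ref{thm:reg}) and to $L$-values (Theorem~\ref{thm:modular}), and then return to twisted Laplacians (Theorem~\ref{thm:Delta}).

\subsection{The space of Mahler measures}

Let $\M$ be the set of all numbers $r\,m(R)$, where $r\in\Q$ and $R$ is a non-zero rational function over $\Q$ in any number of variables. It is a $\Q$-vector space.

\begin{theorem}
\label{thm:main}
If $I$ is a logarithmic period of length at most $N$, with $N\ge1$, then $\re(2\pi i\,I)\in\M_{3N-2}$. Moreover,
\[
\M=\re(2\pi i\,\Lambda)=\bigcup_{d\ge1}\M_d.
\]
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:cube} and~\ref{prop:torus}, $I$ is the sum of a rational number and of elements of $\Lambda(\T^{3k-3}\times[0,1])$ with $1\le k\le N$. The rational number does not contribute to $\re(2\pi i\,I)$, so the first claim follows from Proposition~\ref{prop:twist}. It gives $\re(2\pi i\,\Lambda)\subset\bigcup_d\M_d\subset\M$. The remaining inclusion is~(\ref{equ:easy}).
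\end{proof}

\begin{corollary}
\label{cor:ring}
The space $\M$ contains the following numbers:
\begin{enumerate}
\item $\mu_1\mu_2\mu_3/\pi^2$, for all $\mu_1,\mu_2,\mu_3\in\M$;
\item $\zeta(s_1,\dots,s_k)/\pi^{w-1}$, for every convergent multiple zeta value of odd weight $w=s_1+\dots+s_k$.
\end{enumerate}
\end{corollary}

\begin{proof}
By~(\ref{equ:easy}), the ring $\Lambda$ contains $I=\mu_1\mu_2\mu_3/(2\pi i)^3$, and $2\pi i\,I=-\mu_1\mu_2\mu_3/4\pi^2$. A multiple zeta value of weight $w$ is, up to sign, the absolutely convergent integral over $\{0<t_1<\dots<t_w<1\}$ of a product of $w$ forms $\dl t_j$ or $\dl(1-t_j)$. Its quotient $I$ by $(2\pi i)^w$ thus lies in $\Lambda$, and $2\pi i\,I$ is real when $w$ is odd.
\end{proof}

\subsection{Beilinson's regulator}

Let $X$ be a smooth projective variety over $\Qb$, not necessarily connected, and let $q\ge p\ge 1$. Since $F^qH^{p-1}(X(\C);\C)=0$ and $p<2q$, the real Deligne cohomology group $H^p_{\mathcal D}(X(\C),\R(q))$ is equal to $H^{p-1}(X(\C);(2\pi i)^{q-1}\R)$. Beilinson's regulator~\cite{Bei1} is therefore a map
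\[
\reg\colon H^p_{\mathrm{mot}}(X,\Q(q))\longrightarrow H^{p-1}\big(X(\C);(2\pi i)^{q-1}\R\big).
\]

We use Goncharov's formula~\cite{Gon} in its cubical version, which Burgos Gil, Feliu and Takeda~\cite{BFT} proved to agree with Beilinson's regulator. Put $n=2q-p$. A class $\xi\in H^p_{\mathrm{mot}}(X,\Q(q))=\mathrm{CH}^q(X,n)\otimes\Q$ is represented by a cycle $Z$ of codimension $q$ in $X\times(\mathbb P^1\setminus\{1\})^n$, defined over $\Qb$ and meeting the faces $\{z_j=0,\infty\}$ and their intersections properly. There is a form $\eta$ with the following properties.
\begin{enumerate}
\item It is a rational combination of products $\log|z_j|\,\vartheta_1\wedge\dots\wedge\vartheta_{n-1}$, where each $\vartheta$ is some $\dl z_k$ or $\dl\overline{z}_k$.
\item It is locally integrable on a resolution of the closure of each component of $Z$ in $X\times(\mathbb P^1)^n$. Thus $\int_Z\eta\wedge\alpha$ converges absolutely for every continuous form $\alpha$ on $X(\C)$, and is continuous in $\alpha$ for the uniform norm.
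\item If $\alpha$ is a smooth closed form which is Poincar\'e dual to $\gamma\in H_{p-1}(X(\C);\Q)$, then up to a non-zero rational factor depending on conventions,
\begin{equation}
\label{equ:Gon}
\langle\reg\xi,\gamma\rangle=(2\pi i)^{q-n}\int_Z\eta\wedge\alpha.
\end{equation}
\end{enumerate}

\begin{theorem}
\label{thm:reg}
For all $\xi\in H^p_{\mathrm{mot}}(X,\Q(q))$ and $\gamma\in H_{p-1}(X(\C);\Q)$, the real number $(2\pi i)^{1-q}\langle\reg\xi,\gamma\rangle$ belongs to $\M$.
\end{theorem}

\begin{proof}
We may assume that $X$ is connected. The point is to choose the form $\alpha$ logarithmic as well. Let $U_1,\dots,U_r$ be a good open cover of $X(\C)$, and let $c$ be a rational \v Cech cocycle, of degree $e$ say, representing the Poincar\'e dual of $\gamma$. For every smooth partition of unity $(\lambda_j)$ subordinate to the cover, this class is represented up to a fixed sign by the closed form
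\begin{equation}
\label{equ:alpha}
\alpha=\sum_{j_0,\dots,j_e}c(j_0,\dots,j_e)\,\lambda_{j_0}\,d\lambda_{j_1}\wedge\dots\wedge d\lambda_{j_e};
\end{equation}
see~\cite[\S 9]{BT}. By (2) and approximation, formula~(\ref{equ:Gon}) remains valid for this $\alpha$ when the partition of unity is only $C^1$.

Embed $X(\C)$ as a compact Nash submanifold of a Euclidean space. Cover it by finitely many open balls with rational centers and radii, so small that the trace of each closed ball on $X(\C)$ lies in some $U_j$. Assign each ball to one such $j$. Let $\psi_j$ be the sum, over the balls assigned to $j$, of the functions $\max(0,\rho^2-|x-x_0|^2)^2$, where $x_0$ is the center and $\rho$ the radius. Set $\mu_0=0$ and
\[
\mu_j=\frac{\psi_1+\dots+\psi_j}{\psi_1+\dots+\psi_r},\qquad
\lambda_j=\frac{4}{\pi}\big(\arctan\mu_j-\arctan\mu_{j-1}\big).
\]
Then $(\lambda_j)$ is a $C^1$ partition of unity subordinate to the cover. The $\mu_j$ are semi-algebraic and $\exp(2i\arctan\mu)=(1+i\mu)/(1-i\mu)$, so each $2\pi i\lambda_j$ is a logarithm.

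Up to a null set, each component of $Z(\C)$ is a finite union of semi-algebraic cells on which the coordinates $z_k$ have smooth logarithms. By (1) and~(\ref{equ:alpha}), $(2\pi i)^{-n}\eta\wedge\alpha$ is a logarithmic form on each cell. It is absolutely integrable by (2), so $I=(2\pi i)^{-n}\int_Z\eta\wedge\alpha$ lies in $\Lambda$. By~(\ref{equ:Gon}), the real number in the statement is a rational multiple of $2\pi i\,I$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Special values of $L$-functions}

Let $f$ be a newform of weight $k\ge2$ with rational Fourier coefficients. The function $L(f,s)$ has a simple zero at each integer $-j\le0$, and the weak form of Beilinson's conjecture is known there. It is due to Beilinson for $k=2$~\cite{Bei2,SS}, and to Deninger-Scholl and Gealy in higher weight~\cite[\S 5]{DS},~\cite{Gea}. We need the following statement. On a smooth projective Kuga-Sato variety $X$ of dimension $k-1$ (a modular curve if $k=2$), there are a class $\xi\in H^k_{\mathrm{mot}}(X,\Q(k+j))$ and a non-zero class $\delta\in H^{k-1}(X(\C);\Q)$ such that
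\[
\reg\xi=(2\pi i)^{k+j-1}L'(f,-j)\,\delta.
\]

\begin{theorem}
\label{thm:modular}
For every such $f$ and every $j\ge0$, we have $L'(f,-j)=r\,m(P/Q)$, where $r\in\Q$ and $P,Q$ are integer polynomials without zeros on the torus. The same holds for $L'(E,-j)$, for every elliptic curve $E$ over $\Q$.
\end{theorem}

\begin{proof}
Choose a rational homology class $\gamma$ with $\langle\delta,\gamma\rangle=1$. Theorem~\ref{thm:reg} with $p=k$ and $q=k+j$ gives $L'(f,-j)\in\M$, and $\M=\bigcup_d\M_d$ by Theorem~\ref{thm:main}. The last assertion follows from the modularity of $E$.
\end{proof}

At a zero of higher order, one obtains a determinant.

\begin{corollary}
Let $F$ be a number field and let $q\ge2$. Suppose that $\zeta_F$ vanishes to order $d\ge1$ at $1-q$. Then its leading Taylor coefficient at this point is a rational multiple of $\det\big(m(R_{jk})\big)_{1\le j,k\le d}$, for some rational functions $R_{jk}$ over $\Q$.
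\end{corollary}

\begin{proof}
By Borel's theorem~\cite{Bor} and the comparison of the regulators of Borel and Beilinson~\cite{Bur}, this coefficient is a rational multiple of the determinant of the numbers $(2\pi i)^{1-q}\langle\reg\xi_j,\sigma_k\rangle$. Here the $\xi_j$ form a basis of $H^1_{\mathrm{mot}}(\operatorname{Spec}F,\Q(q))$, and the $\sigma_k$ are $d$ of the embeddings of $F$ in $\C$. Apply Theorem~\ref{thm:reg} to $X=\operatorname{Spec}(F\otimes\Qb)$, and bring the rational factors to a common denominator.
\end{proof}

\subsection{Mahler measures and discrete Laplacians}

Let $G$ be a finite graph whose oriented edges carry labels $\alpha(e)\in\Z^d$, with $\alpha(\bar e)=-\alpha(e)$. The labels define a $\Z^d$-periodic covering graph, which we assume to be connected. Each character $z\in\T^d$ gives a twisted Laplacian, as in~\cite{Cim}:
\[
(\Delta^z f)(v)=\sum_{e=(v,w)}\big(f(v)-z^{\alpha(e)}f(w)\big).
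\]
The number $h(G)=m(\det\Delta^z)$ is the {\em tree entropy\/} of the periodic graph, that is, the exponential growth rate of its number of spanning trees per fundamental domain~\cite{Lyo}. For the square lattice it is a dilogarithm divided by $\pi$. Since Theorem~\ref{thm:main} provides polynomials without zeros on the torus, we can now determine the span of these numbers in general.

\begin{theorem}
\label{thm:Delta}
The tree entropies of connected periodic graphs span $\M$ over $\Q$.
\end{theorem}

\begin{proof}
Let $\mathcal H\subset\M$ denote their span. By Theorem~\ref{thm:main}, we must show that $m(P)\in\mathcal H$ if $P\in\Q[z_1^{\pm1},\dots,z_d^{\pm1}]$ has no zero on $\T^d$. Replacing $P$ by $P(z)P(z^{-1})$, we may assume that $P$ is positive on $\T^d$ and invariant under $z\mapsto z^{-1}$.

Let $\|\cdot\|$ be the sum of the moduli of the Fourier coefficients. It is a Banach algebra norm, and $\|\log P\|$ is finite because $\log P$ is smooth. So $\|P^{-1/K}-1\|<1$ for a large integer $K$. Approximate $P^{-1/K}$ by an invariant Laurent polynomial $S$ with rational coefficients, so closely that $\|S-1\|<1$ and $\|PS^K-1\|<1$. As $m(P)=m(PS^K)-K\,m(S)$, we may assume in addition that $\|P-1\|<1$.

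For a suitable positive integer $c$, we then have
\begin{equation}
\label{equ:signed}
cP=4k+\sum_{j=1}^n\big(2-\epsilon_j(z^{\alpha_j}+z^{-\alpha_j})\big),
\end{equation}
with an integer $k\ge d$, signs $\epsilon_j=\pm1$, and vectors $\alpha_j\in\Z^d$ which may be repeated. Let $G$ be the graph with one vertex and the following loops. For each $j$ there is a loop with label $\alpha_j$ and sign $\epsilon_j$. There are also $k$ pairs of loops, the two loops of a pair having opposite signs and the same basis vector of $\Z^d$ as label, and every basis vector being used.

The signs define a character of order two, and the Laplacian of $G$ twisted by both $z$ and this character is the right-hand side of~(\ref{equ:signed}). Let $\widetilde G$ be the corresponding double cover of $G$. Thanks to the pairs of loops, the periodic graphs of $G$ and $\widetilde G$ are connected. Splitting the functions on $\widetilde G$ into even and odd ones gives
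\[
\det\Delta^z(\widetilde G)=\det\Delta^z(G)\cdot cP(z).
\]
So $m(cP)=h(\widetilde G)-h(G)\in\mathcal H$. The same construction with $n=0$ shows that $\log c=\log(4dc)-\log(4d)$ lies in $\mathcal H$. Hence $m(P)\in\mathcal H$.
\end{proof}

\end{document}
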